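\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gen}{\mathrm{gen}}

\begin{document}

\title{Sums of two squares and two cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11E20, 11F37, 11L07}
\maketitle

{\bf Abstract:} We prove that every sufficiently large integer $n$ is a sum of two squares and two positive cubes. We find values of $s$ for which $n-2s^3$ is divisible by a square larger than $s$, by averaging the roots of a cubic congruence over square moduli. The many prime factors of this square then give a saving in the cuspidal part of the theta series of $x_1^2+x_2^2+6st^2$. The recent zero-free half-plane for Hecke $L$-functions over $\Q(\sqrt{-3})$ is used only to supply small primes modulo which $4n$ is a cube. Without it, we obtain all large integers as sums of two squares, two cubes and one $k$-th power, for every $k$.\\

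{\bf Keywords:} Waring's problem, ternary quadratic forms, cubic congruences, square moduli, Hecke operators

\section{Main result}
Let $R(n)$ be the number of solutions in positive integers of
\begin{equation}\label{eq}
n=x_1^2+x_2^2+x_3^3+x_4^3 .
\end{equation}
One expects $R(n)$ to be roughly $n^{2/3}$. The reciprocals of the exponents add up to $5/3$, well short of the value $2$ which the circle method needs to exceed. To our knowledge, it has remained open whether $R(n)>0$ for all large $n$. With a third cube, the following is due to Linnik \cite{Li}, and Hooley \cite{Ho2} obtained the corresponding asymptotic formula.

\begin{theorem}\label{linnik}
Every sufficiently large integer is a sum of two squares and three non-negative cubes.
\end{theorem}

Golubeva \cite{Go1,Go2} used ternary quadratic forms to replace the third cube by several higher powers, for example those with exponents $4$, $16$ and $4k+1$. Her method was developed by Wooley \cite{Wo}, partly under the Generalized Riemann Hypothesis, and by Waibel \cite{Wa1}. In these works the higher powers are used to create a large square factor, and a single power of large degree is not enough. We remove the additional summands altogether.

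\begin{theorem}\label{main}
Let $\varepsilon>0$. Then $R(n)\ge n^{1/2-\varepsilon}$ for all sufficiently large $n$. In particular, every sufficiently large integer is a sum of two squares and two positive cubes.
\end{theorem}

Call a prime $p$ {\it admissible} for $n$ if $p\equiv 7\bmod 12$, $p\nmid n$, and $4n$ is a cube modulo $p$. Most of the paper is devoted to the following criterion.

\begin{theorem}\label{crit}
Let $\varepsilon>0$, and let $n$ be sufficiently large in terms of $\varepsilon$. If at least $3(\log n)^{4/5}$ primes $p\le \exp((\log n)^{1/10})$ are admissible for $n$, then $R(n)\ge n^{1/2-\varepsilon}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $k\in\mathbb{N}$ and $\varepsilon>0$. Every sufficiently large integer $n$ can be written as $x_1^2+x_2^2+x_3^3+x_4^3+x_5^k$ with positive integers $x_i$ and $x_5\le n^{\varepsilon}$.
\end{corollary}

To pass from Theorem \ref{crit} to Theorem \ref{main}, we quote the following result from the preprint \cite{OAI}. Any fixed abscissa less than $1$ would do. Theorem \ref{crit} and Corollary \ref{cor} do not depend on it.

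\begin{theorem}[OpenAI]\label{qrh}
No finite-order Hecke $L$-function over $\Q(\sqrt{-3})$ has a zero with real part greater than $7/8$.
\end{theorem}

We now outline the proof. Fixing $x_3+x_4=2s$, we have to represent $m=n-2s^3$ by $x_1^2+x_2^2+Nt^2$, where $N=6s$ and $m\asymp N^3$. As in Golubeva's work, we want to write $m=m_0b^2$ with $b$ large, because Hecke theory gives an essentially optimal bound in the $b$-aspect. There are two obstacles.

First, the Weil--Sali\'e bound handles $m_0$ optimally only if $m_0$ is smaller than $N^2$. So $b^2$ must be larger than the range of $s$, and we need unusually small roots of $2s^3\equiv n\bmod b^2$. We find them by letting $b$ contain many admissible primes, evaluating the resulting exponential sums to square moduli, and averaging over one large prime factor of $b$. This step adapts an idea of Hooley \cite{Ho1}.

Second, even optimal bounds for the Fourier coefficients lead to an error term $(Nm)^{1/4}$, which is as large as the main term $(m/N)^{1/2}$. However, a normalized Hecke eigenvalue has mean square $1$ but mean absolute value less than $1$. We exploit this at many prime factors of $b$ by distributing Hecke operators over the two factors in the Cauchy--Schwarz inequality. Savings of this kind were obtained for toric periods by Blomer and Brumley \cite{BB} and, with weights in the Cauchy--Schwarz inequality, by Blomer, Brumley and Radziwi\l\l\ \cite{BBR}. For this step we need a version of the norm bounds for theta series in \cite{Bl,Wa2} which includes Hecke operators and loses no factor $N^\varepsilon$.

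Below, $\tau$ and $\omega$ count divisors and distinct prime factors, $e(x)=e^{2\pi ix}$, and $\varepsilon$ denotes an arbitrarily small positive number, not always the same one. Implied constants may depend on $\varepsilon$.

\section{Reduction to a ternary quadratic form}
Until section \ref{proofs}, let $n$ be large and satisfy the hypothesis of Theorem \ref{crit}. Put
$$
\LL:=\log n,\qquad P:=n^{1/3},\qquad I:=(0.6P,\,0.7P].
$$
For an integer $s\in I$ we write
$$
N:=6s,\qquad m:=n-2s^3,\qquad Q(x_1,x_2,t):=x_1^2+x_2^2+Nt^2,
$$
and we let $r(m)$ be the number of integer representations of $m$ by $Q$. We have $0.3n<m<0.6n<6s^3$. Hence $Q(x_1,x_2,t)=m$ implies $|t|<s$, and
$$
n=x_1^2+x_2^2+(s+t)^3+(s-t)^3 .
$$
Only $O(n^\varepsilon)$ of these representations have $x_1x_2=0$. So Theorem \ref{crit} follows if we find $n^{1/6-\varepsilon}$ integers $s\in I$ with
\begin{equation}\label{goal}
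r(m)\gg P\LL^{-2}.
\end{equation}

Let $\rho:=\lceil \LL^{4/5}\rceil$, and let $\kappa$ be a product of $\rho$ distinct admissible primes in the interval $(\LL^{4/5},\exp(\LL^{1/10})]$. Then
\begin{equation}\label{kappa}
\log\kappa\ll \LL^{9/10},\qquad \sum_{p|\kappa}p^{-1/2}\ll \LL^{2/5},\qquad \sum_{p|\kappa}p^{-2}\ll\LL^{-4/5}.
\end{equation}
Define
$$
V:=e^{\rho/100},\qquad K:=P^{1/2}V/\kappa=n^{1/6+o(1)},
$$
and let $\KK$ be the set of primes $\ell\in(K,2K]$ with $\ell\equiv2\bmod 3$ and $\ell\nmid n$. Thus $|\KK|\gg K/\LL$. The congruence $2s^3\equiv n$ has one root modulo $\ell^2$ for $\ell\in\KK$. For $p|\kappa$ it has three roots modulo each power of $p$, and these are distinct modulo $p$.

\section{Averaging over square moduli}
The modulus $(\kappa\ell)^2$ exceeds the length of $I$ by a factor of about $V^2$. The next lemma nevertheless counts the roots lying in $I$. Its error term does not depend on $q$.

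\begin{lemma}\label{roots}
Let $\kappa'|\kappa$ and $\rho':=\omega(\kappa')$. Let $q\in\mathbb{N}$ be coprime to $\kappa'$ and to all $\ell\in\KK$, and let $a\in\Z$. The number of pairs $(\ell,s)$ with $\ell\in\KK$, $s\in I$, $s\equiv a\bmod q$ and $(\kappa'\ell)^2\mid n-2s^3$ is
$$
\frac{3^{\rho'}|I|}{q\kappa'^2}\sum_{\ell\in\KK}\frac1{\ell^2}+O\left(3^{\rho'/2}\LL^3|\KK|\right).
$$
\end{lemma}

\begin{proof}
Fix $\ell$ and put $q':=q\ell^2\kappa'^2$. The conditions confine $s$ to $3^{\rho'}$ classes $\sigma_\nu\bmod q'$, indexed by the roots $\nu$ of $2\nu^3\equiv n\bmod\kappa'^2$. By the Chinese remainder theorem,
$$
\frac{\sigma_\nu}{q'}\equiv\frac{\nu\,\overline{q\ell^2}}{\kappa'^2}+\beta\bmod 1,
$$
where $\beta$ does not depend on $\nu$. By the Erd\H{o}s--Tur\'an inequality with $H:=3^{\rho'/2}$, the number of $s\in I$ in these classes is
$$
\frac{3^{\rho'}|I|}{q'}+O\Bigg(\frac{3^{\rho'}}{H}+\sum_{h\le H}\frac{|E(h\overline{q\ell^2})|}{h}\Bigg),\qquad\mbox{where}\quad E(c):=\sum_\nu e\left(\frac{c\nu}{\kappa'^2}\right).
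$$
Since $K>\kappa^2$, we have
$$
\sum_{\ell\in\KK}|E(h\overline{q\ell^2})|^2\ll\frac{K}{\kappa'^2}\sum_{\substack{u\bmod\kappa'^2\\(u,\kappa')=1}}|E(h\overline{q}u^2)|^2 .
$$
The sum over $u$ is a product over $p|\kappa'$ of the sums
$$
\sum_{\nu,\nu'}\ \sum_{\substack{u\bmod p^2\\ p\nmid u}}e\left(\frac{ch(\nu-\nu')u^2}{p^2}\right),
$$
where $p\nmid c$ and $\nu,\nu'$ run over the three roots modulo $p^2$. If $p\nmid h$ and $\nu\ne\nu'$, the inner sum vanishes, as we see by writing $u=u_0+pu_1$ and summing over $u_1\bmod p$. So the factor at $p$ is at most $3p^2$ if $p\nmid h$, and at most $9p^2$ otherwise. By Cauchy--Schwarz,
$$
\sum_{\ell\in\KK}|E(h\overline{q\ell^2})|\ll\left(|\KK|K3^{\rho'+\omega(h)}\right)^{1/2}\ll3^{\rho'/2}\LL^{1/2}|\KK|\tau(h).
$$
Summing over $h$ completes the proof.
\end{proof}

\section{Choice of $s$}
Let $\chi_s$ be the primitive quadratic character attached to $\Q(\sqrt{-Nm})$.

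\begin{lemma}\label{choice}
At least $n^{1/6-\varepsilon}$ integers $s\in I$ have the following properties.
\begin{itemize}
\item[(i)] $(m,N)\le2$ and $8\nmid N$. For some $t\in\{0,1\}$, the number $m-Nt^2$ is $1\bmod4$ or $2\bmod8$.
\item[(ii)] $(\kappa\ell)^2|m$ for some $\ell\in\KK$, and $p^4\nmid m$ for all $p|\kappa$.
\item[(iii)] $\tau(N)\le\exp(\LL^{3/5})$.
\item[(iv)] $L(1,\chi_s)\gg1/\LL$.
\end{itemize}
\end{lemma}

\begin{proof}
We first fix $s$ modulo $12$. Since $m\equiv n+s\bmod3$, we can choose $s\bmod 3$ with $3\nmid sm$. If $n$ is odd, take $s\equiv1\bmod4$, so that $m$ is odd and $N\equiv2\bmod4$. If $4|n$, take the odd class $s\bmod4$ for which $m\equiv n-2s\equiv2\bmod8$. If $n\equiv2\bmod4$, take $s\equiv2\bmod4$, so that $m\equiv2\bmod4$ and $N\equiv4\bmod8$. In each case, (i) holds as soon as no prime $p\ge5$ divides both $s$ and $n$.

Let $\mathcal{A}$ be the set of pairs $(\ell,s)$ with $\ell\in\KK$, with $s\in I$ in the chosen class, and with $(\kappa\ell)^2|m$. Put
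$$
X:=\frac{3^\rho|I|}{12\kappa^2}\sum_{\ell\in\KK}\frac1{\ell^2}\asymp3^\rho|\KK|V^{-2}.
$$
If $d$ is coprime to $6\kappa$ and to all $\ell\in\KK$, then Lemma \ref{roots} gives
\begin{equation}\label{Ad}
\sharp\{(\ell,s)\in\mathcal{A}:\ d|s\}=X/d+O\left(Xe^{-\rho/2}\right).
\end{equation}
Let $J:=2\lceil(\log\LL)^2\rceil$. There are at most $\LL$ primes $p\ge5$ dividing $n$, and the sum of their reciprocals is at most $\log\LL$. By \eqref{Ad} and the Bonferroni inequalities, the number of pairs in $\mathcal{A}$ with $s$ divisible by none of these primes is at least
\begin{equation}\label{sifted}
X\prod_{p|n,\ p\ge5}\left(1-\frac1p\right)-X\frac{(\log\LL)^J}{J!}-O\left(\LL^JXe^{-\rho/2}\right)\gg\frac{X}{\log\LL}.
\end{equation}
These pairs satisfy (i). We discard two small subsets.

If $\omega(s)>J\LL^{1/2}+2$, then the product $d$ of the $J$ least prime factors $p\ge5$ of $s$ is at most $\exp(\LL^{1/2})$. It is coprime to $\kappa$, since $\kappa|m$ and $(\kappa,n)=1$. By \eqref{Ad}, the number of such pairs is
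$$
\ll X\frac{(\log\LL)^J}{J!}+X\exp\left(\LL^{1/2}-\rho/2\right)\ll\frac{X}{\LL}.
$$
For the other pairs, $\tau(N)\le(2\LL)^{\omega(s)+2}$, which gives (iii).

If $p|\kappa$ and $p^4|m$, then $s$ lies in one of three classes modulo $12p^4$. By Lemma \ref{roots} with $\kappa'=\kappa/p$, this happens for $X/p^2+O(Xe^{-\rho/2})$ pairs. By \eqref{kappa}, the total over $p|\kappa$ is $O(X\LL^{-4/5})$.

Thus $\gg X/\log\LL$ pairs satisfy (i)--(iii). Each $s$ occurs in at most three pairs, since $K^8>n$. This gives $n^{1/6-\varepsilon}$ values of $s$.

Finally, $\chi_s$ has conductor at most $n^2$. By the theorem of Landau and Page, all real primitive characters $\chi$ of conductor at most $n^2$, with at most one exception, satisfy $L(1,\chi)\gg1/\LL$ (see \cite[Chapter 11]{MV}). Let $D$ be the conductor of the exception, and suppose that $\chi_s$ is this character. Since $(s,m)\le2$, we have $s=d_1u^2$ and $m=d_2v^2$ with $d_1,d_2|6D$. Then $n=2d_1^3(u^3)^2+d_2v^2$, which has $O(n^\varepsilon)$ solutions for each of the $O(n^\varepsilon)$ choices of $d_1,d_2$. So (iv) fails for only $O(n^\varepsilon)$ values of $s$.
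\end{proof}

From now on, $s$ and $\ell$ are as in Lemma \ref{choice}. Note that $(\kappa\ell,2N)=1$.

\section{Evaluation of the main term}
Let $r_\gen(m)$ be the weighted mean of the number of representations of $m$ over the genus of $Q$. Siegel's formula states that
$$
r_\gen(m)=2\pi\left(\frac mN\right)^{1/2}\prod_p\delta_p,\qquad\delta_p:=\lim_{j\to\infty}p^{-2j}\sharp\{v\bmod p^j:\ Q(v)\equiv m\bmod p^j\}.
$$
For odd $p$ we count non-singular solutions modulo $p$. This gives $\delta_p=1+\chi_s(p)/p$ if $p\nmid Nm$, and $\delta_p\ge1-1/p$ if $p$ divides exactly one of $N$ and $m$. By (i), there is no other case. Also by (i), we can choose $x_2$ and $t$ modulo $8$ with $m-Nt^2-x_2^2\equiv1\bmod8$, so $\delta_2\ge1/64$. Using (iv), we obtain
\begin{equation}\label{mainterm}
r_\gen(m)\gg P\,L(1,\chi_s)\prod_{p|Nm}\left(1-\frac1p\right)^2\gg P\LL^{-2}.
\end{equation}

We also need to know that the genus of $Q$ is a single spinor genus. By \cite[102:9]{OM}, it is enough that the spinor norms of the proper automorphisms of $Q$ over $\Z_p$ contain all units, for every $p$. For odd $p$ this holds because $x_1^2+x_2^2$ represents all units. For $p=2$, the reflection in $v\in\Z^3$ is integral if $4\nmid Q(v)$. The vectors $(1,0,0)$ and $(1,2,0)$ give the spinor norm $5$. A unit congruent to $3$ modulo $4$ is given by $(1,0,0)$ and $(1,0,1)$ if $2\|N$, and by $(1,1,0)$ and $(1,1,1)$ if $4\|N$. These generate the units modulo squares.

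\section{Hecke operators}
We work with modular forms $f(z)=\sum a_f(\mu)e(\mu z)$ of weight $3/2$ for $\Gamma:=\Gamma_0(4N)$ with character $\left(\frac{4N}{\cdot}\right)$, and with the inner product
$$
\langle f_1,f_2\rangle:=\int_{\Gamma\backslash\mathbb{H}}f_1(z)\overline{f_2(z)}\,y^{-1/2}\,dx\,dy,\qquad z=x+iy.
$$
Let $\mathcal{S}$ be the space of cusp forms orthogonal to all unary theta series. For $p\nmid2N$, the Hecke operator $T(p^2)$ is given by
\begin{equation}\label{hecke}
a_{T(p^2)f}(\mu)=a_f(p^2\mu)+\left(\frac{-N\mu}{p}\right)a_f(\mu)+p\,a_f(\mu/p^2).
\end{equation}
We put $\lambda_p:=p^{-1/2}T(p^2)$ and use the following standard facts (see \cite{Sh,SP,DS}).
\begin{itemize}
\item The $\lambda_p$ are commuting self-adjoint operators on $\mathcal{S}$ with eigenvalues in $[-2,2]$. The bound follows from the Shimura correspondence and the Ramanujan bound in weight $2$.
\item The theta series $\theta_\gen$ of the genus of $Q$ is orthogonal to all cusp forms and is an eigenfunction of every $\lambda_p$.
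\item The theta series $\theta$ of $Q$ differs from that of its spinor genus by an element of $\mathcal{S}$.
\end{itemize}
By the last section, $g:=\theta-\theta_\gen$ lies in $\mathcal{S}$, and
\begin{equation}\label{split}
r(m)=r_\gen(m)+a_g(m).
\end{equation}

Let $j$ be the largest integer with $\ell^{2j}|m$, so that $1\le j\le3$, and write
$$
m=m_0b^2,\qquad b:=\kappa\ell^j\ge P^{1/2}V.
$$
By (ii), $p^2\nmid m_0$ for all $p|b$. For these $p$ put $c_p:=\left(\frac{-Nm_0}{p}\right)p^{-1/2}$, and define polynomials by
$$
G_{p,0}:=1,\qquad G_{p,1}(x):=x-c_p,\qquad G_{p,i+1}(x):=xG_{p,i}(x)-G_{p,i-1}(x).
$$
Then $G_{p,i}=U_i-c_pU_{i-1}$, where $U_i(2\cos\vartheta)=\sin((i+1)\vartheta)/\sin\vartheta$. If $u=\prod p^{i_p}$ is composed of primes dividing $b$, then \eqref{hecke} and induction give
\begin{equation}\label{recursion}
a_f(m_0u^2)=u^{1/2}a_{G_uf}(m_0)\quad(f\in\mathcal{S}),\qquad\mbox{where}\quad G_u:=\prod_{p}G_{p,i_p}(\lambda_p).
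\end{equation}

\section{Estimation of a Petersson norm}
\begin{lemma}\label{norm}
For $p|\kappa$ let $\eta_p\in\mathbb{C}$ with $|\eta_p|\le1$, and put $\RR:=\prod_{p|\kappa}(\lambda_p+\eta_p)$. Then
$$
\|\RR g\|^2\ll N^{1/2}\tau(N)\LL^5\,\Pi,\qquad\mbox{where}\quad\Pi:=\prod_{p|\kappa}\left(1+|\eta_p|^2+Cp^{-1/2}\right)
$$
and $C$ is an absolute constant.
\end{lemma}

\begin{proof}
{\it Step 1: Expansion at the cusps.} Let $\Lambda:=\Z^3$, equipped with $Q$, and $\Lambda_p:=\Z_p^3$. By Eichler's commutation relation, $T(p^2)\theta$ is the sum of the theta series of the $p+1$ Kneser $p$-neighbours of $\Lambda$. These lattices agree with $\Lambda$ at all primes other than $p$. Hence $F:=\RR\theta$ is a linear combination of theta series of lattices which agree with $\Lambda$ at the primes dividing $2N$, and
$$
F(z)=\sum_{v\in\kappa^{-1}\Lambda}\phi(v)e(Q(v)z),\qquad\phi=\prod_{p|\kappa}\phi_p.
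$$
Here $\phi_p$ is a function on $\Q_p^3$ which can be read off from \eqref{hecke}:
\begin{equation}\label{phi}
\phi_p(v)=\begin{cases}\eta_p+(p+1)p^{-1/2}&\mbox{if }v\in p\Lambda_p,\\
\eta_p+\left(1+\left(\frac{-NQ(v)}{p}\right)\right)p^{-1/2}&\mbox{if }v\in\Lambda_p\setminus p\Lambda_p,\\
p^{-1/2}&\mbox{if }v\in p^{-1}\Lambda_p\setminus\Lambda_p\mbox{ and }Q(v)\in\Z_p,\\
0&\mbox{otherwise.}\end{cases}
\end{equation}
In particular, $|\phi|\le\kappa$.

All these lattices have the same discriminant form as $\Lambda$, and therefore the same Weil representation. The dual of $\Lambda$ is $\Lambda^*=\frac12\Z\times\frac12\Z\times\frac1{2N}\Z$. So for $\gamma\in SL_2(\Z)$,
$$
(F|\gamma)(z)=\sum_{v\in\kappa^{-1}\Lambda^*}\phi(v)\epsilon_\gamma(v)e(Q(v)z)=:\sum_{\xi\ge0}b_\gamma(\xi)e(\xi z),
$$
where $\epsilon_\gamma(v)$ depends only on the class of $v$ in $\Lambda^*[1/\kappa]/\Lambda[1/\kappa]\cong\Lambda^*/\Lambda$. Let $a$ and $c$ be the entries of the first column of $\gamma$, and let $d:=(c,N)$. The coefficient $\epsilon_\gamma$ is a product of three one-dimensional factors (see \cite[Proposition 1.6]{Shin}). The first two are at most $1$ in modulus. For $c\ne0$, the third has modulus
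$$
(2N|c|)^{-1/2}\Bigg|\sum_{u\bmod c}e\left(\frac{aNu^2+tu}{c}\right)\Bigg|
$$
at the class of $t/(2N)$. This vanishes unless $d|t$, and it is at most $(d/N)^{1/2}$. The same is true for $c=0$. Thus $|\epsilon_\gamma(v)|\le(d/N)^{1/2}$, and $\epsilon_\gamma$ is supported on the lattice $\Lambda(d)$ of vectors
\begin{equation}\label{vectors}
v=\left(\frac{x_1}{2\kappa},\frac{x_2}{2\kappa},\frac{dt}{2N\kappa}\right),\qquad x_1,x_2,t\in\Z.
\end{equation}

{\it Step 2: Reduction to a counting problem.} Since $F-\RR g$ is a multiple of $\theta_\gen$, we have $\|\RR g\|^2=\langle F,\RR g\rangle$. Write this as a sum over $\gamma\in\Gamma\backslash SL_2(\Z)$ of integrals over the standard fundamental domain. Translations permute the cosets, so each integral may be replaced by its average over $4N$ consecutive translates of the domain. Their union lies in $y\ge\sqrt3/2$, and it contains a full period of $F|\gamma$ and $\RR g|\gamma$ at every height $y>1$. As $\RR g$ is a cusp form, we may subtract $b_\gamma(0)$ from $F|\gamma$ in the region $y>1$ without changing the integral. The Cauchy--Schwarz inequality and Parseval's identity then give
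$$
\|\RR g\|^2\ll\sum_\gamma\Bigg(|b_\gamma(0)|^2+\sum_{\xi>0}|b_\gamma(\xi)|^2W(\xi)\Bigg),\qquad W(\xi):=\xi^{-1/2}e^{-\xi}.
$$
At most $[\Gamma_0(d):\Gamma]\ll\LL N/d$ cosets have $(c,N)=d$. Hence
\begin{equation}\label{Sigma}
\|\RR g\|^2\ll\LL\sum_{d|N}\left(\kappa^2+\Sigma_d\right),\qquad\Sigma_d:=\sum_{\substack{v,v'\in\Lambda(d)\\Q(v)=Q(v')>0}}|\phi(v)\phi(v')|W(Q(v)).
\end{equation}
It remains to prove that $\Sigma_d\ll N^{1/2}\LL^4\Pi$. Since $\kappa=N^{o(1)}$, terms of size $\kappa^8N^\varepsilon$ are negligible.

For $v$ as in \eqref{vectors}, put $h:=x_1^2+x_2^2$ and $\Delta:=d^2/N$, so that $Q(v)=(h+\Delta t^2)/(4\kappa^2)$. The equation $Q(v)=Q(v')$ reads $N(h-h')=d^2(t'^2-t^2)$. If $h\ne h'$, it has $O((N(h+h'))^\varepsilon)$ solutions $t,t'$, and $W(Q(v))\ll\kappa e^{-(h+h')/(8\kappa^2)}$. These terms contribute $O(\kappa^8N^\varepsilon)$.

If $h=h'$, then $t'=\pm t$. Every $p|\kappa$ is $3\bmod4$, so $p^i$ divides both $x_1$ and $x_2$ if and only if $p^{2i}|h$. Moreover, $p|h$ implies $p^2|h$. Hence \eqref{phi} gives $|\phi_p(v)|^2\le\Phi_p(h,t)$, where
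$$
\Phi_p(h,t):=\alpha_p1_{p^2|h,\ p|t}+p\beta_p1_{p^4|h,\ p^2|t}+p^{-1}1_{p\nmid h,\ p^2|h+\Delta t^2}
$$
with $\alpha_p=|\eta_p|^2+O(p^{-1/2})$ and $\beta_p=1+O(p^{-1/2})$. Let $\Phi:=\prod_{p|\kappa}\Phi_p$, extend $\alpha$ and $\beta$ multiplicatively, and let $r_2(h)$ count representations as a sum of two squares. We are left with
\begin{equation}\label{diag}
\sum_{(h,t)\ne(0,0)}r_2(h)^2\,\Phi(h,t)\,W\left(\frac{h+\Delta t^2}{4\kappa^2}\right).
\end{equation}

{\it Step 3: The terms with $h=0$.} Expanding $\Phi$ and writing $\kappa=q_1q_2$ and $t=\kappa q_2t'$, we see that these contribute
$$
\ll\sum_{q_1q_2=\kappa}\alpha_{q_1}q_2\beta_{q_2}\sum_{t'\ge1}\frac{e^{-\Delta t'^2/4}}{\Delta^{1/2}q_2t'}\ll N^{1/2}\LL\prod_{p|\kappa}(\alpha_p+\beta_p)\ll N^{1/2}\LL\,\Pi,
$$
because $\Delta\ge1/N$.

{\it Step 4: The terms with $h\ge1$.} The function $t\mapsto\Phi(h,t)$ has period $\kappa^2$ and mean value $\kappa^{-1}\prod_{p|\kappa}M_p(h)$, where
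$$
M_p(h):=\alpha_p1_{p^2|h}+\beta_p1_{p^4|h}+p^{-2}\left(1+\left(\frac{-Nh}{p}\right)\right)1_{p\nmid h}.
$$
The weight in \eqref{diag} decreases with $|t|$, and its integral over $t\in\mathbb{R}$ is $O(\kappa\Delta^{-1/2}\LL e^{-h/(4\kappa^2)})$. We compare the sum over $t$ in each class modulo $\kappa^2$ with this integral. The resulting errors add up to $O(\kappa^8)$, and what remains is
\begin{equation}\label{hsum}
\ll N^{1/2}\LL\sum_{h\ge1}r_2(h)^2e^{-h/(4\kappa^2)}\prod_{p|\kappa}M_p(h).
\end{equation}
Expand the product, writing $\kappa=q_0q_1q_2$ and $h=q_1^2q_2^4h'$ with $(h',q_0)=1$. Then $r_2(h)=r_2(h')\le4\tau(h')$, and $e^{-h/(4\kappa^2)}\le e^{-h'/Y}$ with $Y:=4q_0^2/q_2^2+q_0^{3/2}$. Shiu's theorem \cite{Shiu} gives
$$
\sum_{h'\le x,\ h'\equiv u\bmod q_0}\tau(h')^2\ll\frac{x(\log2x)^3}{\varphi(q_0)}\qquad\mbox{for }(u,q_0)=1\mbox{ and }x\ge q_0^{3/2}.
$$
The sum of $\prod_{p|q_0}\big(1+\big(\frac{-Nu}{p}\big)\big)$ over the reduced classes $u\bmod q_0$ equals $\varphi(q_0)$. So the sum over $h$ in \eqref{hsum} is
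$$
\ll\LL^3\sum_{q_0q_1q_2=\kappa}\alpha_{q_1}\beta_{q_2}\left(q_2^{-2}+q_0^{-1/2}\right)=\LL^3\prod_{p|\kappa}\left(1+\alpha_p+\frac{\beta_p}{p^2}\right)+\LL^3\prod_{p|\kappa}\left(p^{-1/2}+\alpha_p+\beta_p\right),
$$
which is $O(\LL^3\Pi)$. Thus $\Sigma_d\ll N^{1/2}\LL^4\Pi$, and the lemma follows from \eqref{Sigma}.
\end{proof}

\section{Application of Poincar\'e series}
The second factor in the Cauchy--Schwarz inequality is handled by the following variant of Petersson's formula.

\begin{lemma}\label{poincare}
Let $f\in\mathcal{S}$. Let $\mathcal{M}$ be a set of positive integers $\mu\le M$ with $(\mu,N)\le2$, and let $\sigma_\mu\in\mathbb{R}$. Then
$$
\Bigg|\sum_{\mu\in\mathcal{M}}\sigma_\mu\frac{a_f(\mu)}{\mu^{1/4}}\Bigg|^2\ll\|f\|^2\left(1+|\mathcal{M}|\,\tau(N)\frac{M^{1/2}}{N}e^{O(\sqrt{\log M})}\right)\sum_{\mu\in\mathcal{M}}\sigma_\mu^2 .
$$
\end{lemma}

\begin{proof}
Let $\mathcal{P}_\mu$ be the Poincar\'e series for $\Gamma$, with our weight and character, formed from the function $\mu^{1/4}1_{[1,2]}(\mu y)e(\mu z)$. It is bounded and has compact support modulo $\Gamma$. Unfolding gives
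$$
\langle f,\mathcal{P}_\mu\rangle=c_0\mu^{-1/4}a_f(\mu),\qquad c_0:=\int_1^2e^{-4\pi y}y^{-1/2}dy,
$$
and
$$
\langle\mathcal{P}_\mu,\mathcal{P}_\nu\rangle=c_01_{\mu=\nu}+(\mu\nu)^{1/4}\sum_{c>0,\ 4N|c}S(\mu,\nu;c)\,\mathcal{I}(c).
$$
Here $S(\mu,\nu;c)$ is the Kloosterman sum with the theta multiplier and the character $\left(\frac{4N}{\cdot}\right)$, and
$$
|\mathcal{I}(c)|\le\iint y^{-1/2}|cz|^{-3/2}\,dx\,dy,
$$
the integral being over $1\le\nu y\le2$ and $1\le\mu y/|cz|^2\le2$. This region is empty if $c>M$. In it, $|cz|^2\asymp\mu/\nu$ and $x\ll(\mu/\nu)^{1/2}/c$. Therefore $\mathcal{I}(c)\ll(\mu\nu)^{-1/4}c^{-1}$.

Since the character is real, we have the Weil--Sali\'e bound $S(\mu,\nu;c)\ll\tau(c)(\mu,\nu,c)^{1/2}c^{1/2}$ (see \cite{Iw,Wa1}). Writing $c=4Nc'$, we get
$$
\langle\mathcal{P}_\mu,\mathcal{P}_\nu\rangle-c_01_{\mu=\nu}\ll\frac{\tau(N)}{N^{1/2}}\sum_{c'\le M/N}\frac{\tau(c')(\mu,c')^{1/2}}{c'^{1/2}}\ll\tau(N)\frac{M^{1/2}\log2M}{N}\sum_{d|\mu}\frac{\tau(d)}{d^{1/2}}.
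$$
The last sum is $\prod_{p|\mu}(1+O(p^{-1/2}))\le e^{O(\sqrt{\log M})}$. Now apply the Cauchy--Schwarz inequality to $\langle f,\sum\sigma_\mu\mathcal{P}_\mu\rangle$.
\end{proof}

\section{Estimation of the error term}
The polynomials $U_i$ are orthonormal for the measure $d\mu_{ST}=\frac1{2\pi}\sqrt{4-x^2}\,dx$ on $[-2,2]$. The source of our saving is the inequality
$$
\int\frac{x^2}{1+x^2}\,d\mu_{ST}=\frac{3-\sqrt5}{2}<0.39<\frac12 .
$$
By the Weierstrass approximation theorem, we can fix a real polynomial $A$, of degree $B$ say, with
$$
A(x)>\frac{|x|}{|x+i|}\quad\mbox{on }[-2,2],\qquad\int A^2\,d\mu_{ST}<0.39 .
$$
For $p|\kappa$ we have $|c_p|\le\LL^{-2/5}$. So if $n$ is large, then
\begin{equation}\label{A}
|x-c_p|\le A(x)|x+i|\quad\mbox{on }[-2,2],\qquad A=\sum_{h=0}^B\sigma_{p,h}G_{p,h}\quad\mbox{with}\quad\sum_{h=0}^B\sigma_{p,h}^2\le0.4 .
\end{equation}
The last inequality holds because $U_h=\sum_{h'\le h}c_p^{h-h'}G_{p,h'}$.

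Let $\kappa_1$ be a divisor of $\kappa$ with $\rho_1:=\lceil\LL^{2/3}\rceil$ prime factors. Since $A$ is positive on $[-2,2]$, we may define
$$
f:=\prod_{p|\kappa_1}A(\lambda_p)^{-1}\,G_b\,g\in\mathcal{S}.
$$
Let $\RR$ be the operator in Lemma \ref{norm} with $\eta_p=i$ for $p|\kappa_1$ and $\eta_p=-c_p$ for the other $p|\kappa$. Expand $g$ in an orthonormal basis of common eigenfunctions. By \eqref{A} and the bound $|G_{\ell,j}|\le2j+1\le7$ on $[-2,2]$, we have $\|f\|\le7\|\RR g\|$. Hence Lemma \ref{norm}, \eqref{kappa} and (iii) give
\begin{equation}\label{fnorm}
\|f\|^2\ll N^{1/2}2^{\rho_1}e^{O(\LL^{3/5})}.
\end{equation}

On the other hand, \eqref{A} shows that
$$
G_bg=\sum_{u|\kappa_1^B}\sigma(u)G_uf,\qquad\mbox{with}\quad\sum_{u|\kappa_1^B}\sigma(u)^2\le0.4^{\rho_1},
$$
where $\sigma(\prod p^{h_p}):=\prod_{p|\kappa_1}\sigma_{p,h_p}$. Applying \eqref{recursion} first to $g$ and then to $f$, we obtain
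$$
a_g(m)=b^{1/2}a_{G_bg}(m_0)=m^{1/4}\sum_{u|\kappa_1^B}\sigma(u)\frac{a_f(m_0u^2)}{(m_0u^2)^{1/4}}.
$$
We estimate this by Lemma \ref{poincare} with $M=m_0\kappa_1^{2B}$ and $|\mathcal{M}|=(B+1)^{\rho_1}$. Here we use that $b^2$ is larger than $P$. Indeed,
$$
\frac{M^{1/2}}{N}\ll\frac{P^{3/2}\kappa_1^B}{bP}\le\frac{\kappa_1^B}{V},\qquad\log\kappa_1\le\rho_1\LL^{1/10}\ll\LL^{23/30},\qquad\log V\gg\LL^{24/30}.
$$
Together with (iii), this shows that the bracket in Lemma \ref{poincare} is $O(1)$. By \eqref{fnorm},
$$
|a_g(m)|^2\ll(mN)^{1/2}\,0.8^{\rho_1}e^{O(\LL^{3/5})}.
$$
Since $mN\asymp P^4$ and $\log0.8<-1/5$, we conclude that
\begin{equation}\label{error}
a_g(m)\ll P\exp\left(-\LL^{2/3}/10\right).
\end{equation}

\section{Proofs of Theorems \ref{main} and \ref{crit} and Corollary \ref{cor}}\label{proofs}
\begin{proof}[Proof of Theorem \ref{crit}]
By \eqref{mainterm}, \eqref{split} and \eqref{error}, the bound \eqref{goal} holds for each of the $n^{1/6-\varepsilon}$ integers $s$ in Lemma \ref{choice}. Different values of $s$ give different solutions of \eqref{eq}.
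\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Choose $\lceil3\LL^{4/5}\rceil$ primes $p\equiv7\bmod12$ in $(\LL,\LL^2]$ which do not divide $kn$. For each of them, $n-v^k$ has distinct roots in $\overline{\mathbb{F}}_p$. By Weil's bound for cubic character sums, $4(n-v^k)$ is a non-zero cube modulo $p$ for $p/3+O(k\sqrt p)>0$ classes $v$. So the Chinese remainder theorem gives a positive integer $x_5\le\exp(O(\LL^{4/5}\log\LL))$ such that all the chosen primes are admissible for $n-x_5^k$. For large $n$ this number exceeds $n/2$, and Theorem \ref{crit} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbb{K}:=\Q(\sqrt{-3})$. Let $\psi$ be the quadratic Hecke character of $\mathbb{K}$ attached to $\mathbb{K}(i)$, and let $\chi$ be the cubic residue character $\mathfrak{p}\mapsto(4n/\mathfrak{p})_3$, which is principal if $4n$ is a cube. Each character $\eta=\psi^a\chi^c$ has conductor of norm $O(n^2)$. By Theorem \ref{qrh} and the explicit formula (see \cite[Chapter 5]{IK}),
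$$
\sum_{\mathrm{N}\mathfrak{p}\le Y}\eta(\mathfrak{p})\log\mathrm{N}\mathfrak{p}=1_{\eta\ \mathrm{principal}}\cdot Y+O\left(Y^{7/8}\log^2(nY)\right).
$$
Take $Y:=\LL^{20}$, so that the error is $o(Y)$. None of the characters $\psi\chi^c$ is principal. Hence
$$
\sum_{\mathrm{N}\mathfrak{p}\le Y}\left(1-\psi(\mathfrak{p})\right)\left(1+\chi(\mathfrak{p})+\chi(\mathfrak{p})^2\right)\log\mathrm{N}\mathfrak{p}\ge(1+o(1))Y.
$$
The prime ideals of degree two and those dividing $6n$ contribute $o(Y)$. For any other $\mathfrak{p}$, the summand is $6\log p$ if $p=\mathrm{N}\mathfrak{p}$ is admissible for $n$, and $0$ otherwise. So $\gg Y/\log Y$ primes $p\le Y$ are admissible for $n$. Thus every large $n$ satisfies the hypothesis of Theorem \ref{crit}.
\end{proof}

\end{document}
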